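\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{Thm}[subsection]{Theorem}
\newtheorem{Cor}[subsection]{Corollary}
\newtheorem{Lem}[subsection]{Lemma}
\newtheorem{Prop}[subsection]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[subsection]{Definition}
\numberwithin{equation}{section}

\newcommand\CC{\mathbb C}
\newcommand\RR{\mathbb R}
\newcommand\ZZ{\mathbb Z}
\newcommand\TT{\mathbb T}
\newcommand\WW{\mathbb W}
\newcommand\h{\mathfrak h}
\newcommand\fJ{\mathfrak J}
\newcommand\fD{\mathfrak D}
\newcommand\A{\mathcal A}
\newcommand\B{\mathcal B}
\newcommand\cC{\mathcal C}
\newcommand\D{\mathcal D}
\newcommand\E{\mathcal E}
\newcommand\cG{\mathcal G}
\newcommand\cL{\mathcal L}
\newcommand\cO{\mathcal O}
\newcommand\cU{\mathcal U}
\newcommand\sG{\mathsf G}
\newcommand\sN{\mathsf N}
\newcommand\eps{\varepsilon}
\newcommand\lam{\lambda}
\newcommand\kap{\kappa}
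\newcommand\p{\partial}
\newcommand\inst{\mathrm{inst}}
\newcommand\pert{\mathrm{pert}}
\newcommand\const{\mathrm{const}}

\begin{document}

\title[Instanton counting and the holomorphic anomaly]{Instanton counting beyond the prepotential: from quantum periods to the holomorphic anomaly equations for all simple groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a simple gauge group $G$, the logarithm of Nekrasov's partition function can be expanded in the two equivariant parameters $\eps_1,\eps_2$. The first term is the Seiberg--Witten prepotential. According to a conjecture going back to Huang--Klemm and Krefl--Walcher, the higher terms are quasi-modular, and their modular completions satisfy the refined holomorphic anomaly equations.

We prove this to all orders in both parameters and for every $G$, including the exceptional and non-simply-laced groups. The main step is to extend the non-stationary quantum Toda equation to a completed phase space fibred in abelian varieties. A cohomological argument then produces a Heisenberg algebra of conserved quantities, indexed by the first cohomology of a fibre. We show that the partition function is a wave function for this algebra.
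\end{abstract}

\maketitle

\section{Introduction}

\subsection{The partition function}
Fix a simply connected complex group $G$ of rank $r$ whose Lie algebra is simple. We write $\h$ for a Cartan subalgebra, $W$ for the Weyl group, $\Lambda\subset\h$ for the coroot lattice and $h^\vee$ for the dual Coxeter number. The invariant form is normalized so that short coroots have square length $2$. Coordinates on $\h$ are taken in a real orthonormal basis.

Let $\cU^d_G$ be the Uhlenbeck space of framed $G$-bundles on the plane with instanton number $d$ \cite{BFG}. The group $G\times(\CC^*)^2$ acts on it, with equivariant parameters $(a,\eps_1,\eps_2)$, $a\in\h$. The partition function of \cite{Nek} is $Z=Z^{\pert}Z^{\inst}$, where
\begin{gather*}
Z^{\inst}=\sum_{d\ge0}Q^d\int_{\cU^d_G}1,\\
\log Z^{\pert}=-\frac{(a,a)}{2\eps_1\eps_2}\log Q+\sum_{\alpha>0}\bigl(\sG_2(\alpha(a))+\sG_2(\alpha(a)+\eps_1+\eps_2)\bigr).
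\end{gather*}
Here
$$
\sG_1(s)=(e^{\eps_1\p_s}-1)^{-1}\log s,\qquad \sG_2(s)=(e^{\eps_2\p_s}-1)^{-1}\sG_1(s)
$$
are the Stirling series of the gamma and double gamma functions. They are expanded in powers of $\p_s$, with $\p_s^{-2}\log s=\frac12s^2\log s-\frac34s^2$.

Braverman and Etingof \cite{BE} proved that $F=\eps_1\eps_2\log Z$ is regular at $\eps_1=\eps_2=0$. It is symmetric in $\eps_1,\eps_2$. It is also even under $(\eps_1,\eps_2)\mapsto(-\eps_1,-\eps_2)$, because the integrals have even degree and $a\mapsto-a$ comes from an automorphism of $G$. Hence
$$
F=\sum_{n,g\ge0}(\eps_1+\eps_2)^{2n}(\eps_1\eps_2)^gF_{n,g}(a,Q).
$$
Nekrasov's conjecture, proved in \cite{NO,NY} for $SL(n)$ and in \cite{BE} in general, identifies $F_{0,0}$. This paper is about all the other coefficients.

\subsection{The Toda system}\label{SS:toda}
Let $\lam_1,\dots,\lam_r$ be the simple coroots and let $\lam_0=-\theta^\vee$, where $\theta$ is the highest root. Write $\sum n_i\lam_i=0$ with $n_0=1$, and put $d_i=(\lam_i,\lam_i)/2$. Let $\TT$ be the torus with characters $e^\lam=e^{(\lam,x)}$, $\lam\in\Lambda$. The periodic Toda Hamiltonian on $T^*\TT$ is
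\begin{equation}\label{E:H}
H=\tfrac12(p,p)-\sum_{i=0}^rd_iq_i,\qquad q_0=Qe^{\lam_0},\quad q_i=e^{\lam_i}\ \ (i\ge1).
\end{equation}
We put $\deg p=1$ and $\deg q_i=2$, so $Q=\prod q_i^{n_i}$ has degree $2h^\vee$. The Lax representation gives commuting integrals $u_1,\dots,u_r$. They are homogeneous polynomials in $p,q$, and at $q=0$ they are basic $W$-invariants \cite{RS}. Together with $Q$ they define a map to $\B=\h/W\times\CC^*$.

In Section \ref{S:space} we extend this map to a proper one. Let $\B^\circ\subset\B$ be its set of regular values, that is, the complement of the discriminant. The fibre $A_u$ over $u\in\B^\circ$ is a polarized abelian variety. For small $Q$ it contains a real $r$-torus on which all the $q_i$ are small. The periods of $(2\pi i)^{-1}(p,dx)$ over this torus define $a\in\h$, and $(a,Q)$ are local coordinates on $\B^\circ$. We put $\p_i=\p/\p a_i$ and $\tau_{ij}=\p_i\p_jF_{0,0}$.

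The functions $a_i$ and $b_i=\p_iF_{0,0}$ span a local system isomorphic to $H^1(A_u,\CC)$. The subspace $H^{1,0}(A_u)$ is spanned by the components of $b-\tau(u)a$. After a suitable constant quadratic form in $a$ is added to $F_{0,0}$, the subspace $H^{0,1}(A_u)$ is spanned by the components of $b+\overline{\tau(u)}a$, and $\tau+\bar\tau$ is the special K\"ahler metric. We use this normalization in Theorem \ref{T:main}. These facts of special geometry are recovered in Section \ref{SS:period}.

\subsection{Propagators}\label{SS:prop}
Let $S$ be a symmetric matrix and let $N_S\subset H^1(A_u,\CC)$ be spanned by the components of $a-S(b-\tau(u)a)$. In this way one obtains all Lagrangian complements to $H^{1,0}(A_u)$. A multivalued function $S(u)$ on a Zariski open set $U\subset\B^\circ$ is called an \emph{algebraic propagator} if the $N_{S(u)}$ form an algebraic subbundle of the de Rham bundle. Such propagators exist on every affine $U$.

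Let $\tilde F(z)$ be the Taylor series of $F(a+z,Q)$ with the $2$-jet of $F_{0,0}$ and the constant terms of $F_{1,0},F_{0,1}$ removed. Define polynomials $F^S_{n,g}$ in $S$ by the Feynman expansion
\begin{equation}\label{E:feynman}
\sum_{n+g\ge2}(\eps_1+\eps_2)^{2n}(\eps_1\eps_2)^{g-1}F^S_{n,g}
=\log\Bigl(e^{\frac12\eps_1\eps_2\sum S^{ij}\p_{z_i}\p_{z_j}}\,e^{\tilde F(z)/\eps_1\eps_2}\Bigr)\Big|_{z=0}.
\end{equation}
For $S=0$ one gets back $F_{n,g}$. Our main result is the following.

\begin{Thm}\label{T:main}
The following statements hold for every $G$.
\begin{enumerate}
\item For general $a$, each series $F_{n,g}$ converges for small $Q\neq0$. It extends to a holomorphic function on the universal cover of $\B^\circ$.
\item If $S$ is an algebraic propagator on $U$ and $n+g\ge2$, then $F^S_{n,g}$ is a single-valued regular algebraic function on $U$.
\item Take $S=-(\tau+\bar\tau)^{-1}$. For $n+g\ge2$ the function $\hat F_{n,g}=F^S_{n,g}$ is single-valued on $\B^\circ$, and
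\begin{equation}\label{E:hae}
\bar\p\hat F_{n,g}=\frac12\sum_{i,j}\bar\p S^{ij}\Bigl(D_iD_j\hat F_{n,g-1}+\sum_{\substack{n_1+n_2=n\\ g_1+g_2=g}}D_i\hat F_{n_1,g_1}D_j\hat F_{n_2,g_2}\Bigr).
\end{equation}
Here $D$ is the Levi-Civita connection of $\tau+\bar\tau$, and terms with index $(0,0)$ or a negative index are omitted. We put $\hat F_{1,0}=F_{1,0}$ and $\hat F_{0,1}=F_{0,1}-\frac12\log\det(\tau+\bar\tau)$. The holomorphic differentials of these two functions are single-valued.
\end{enumerate}
\end{Thm}

\begin{Cor}\label{C:main}
Let $S$ be an algebraic propagator on $U$. For $n+g\ge2$ the function $F_{n,g}$ is a polynomial, with coefficients in $\cO(U)$, in the $r(r+1)/2$ functions $\sum_{i,j}S^{ij}\p_iu_k\,\p_ju_l$.
\end{Cor}

For $G=SL(2)$ this is the familiar prediction that $F_{n,g}$ is polynomial in the Eisenstein series $E_2$. It is well known that \eqref{E:hae} follows formally from \eqref{E:feynman} \cite{BCOV,Wi,ABK}. The substance of the theorem is that the functions so obtained from the instanton series are invariant under monodromy, and that the ``holomorphic ambiguities'' are rational with poles only on the discriminant. We do not consider the further problem of fixing these rational functions by gap conditions.

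The holomorphic anomaly equations originate in \cite{BCOV}. They were applied to instanton counting with $\eps_1+\eps_2=0$ in \cite{HK1}. The two-parameter conjecture is due to Krefl--Walcher \cite{KW} and Huang--Klemm \cite{HK2}, who tested it for $SL(2)$. For that group, Huang \cite{Hu} derived the equations in the limit $\eps_2\to0$, and Bonelli, Gavrylenko, Majtara and Tanzini \cite{BGMT} derived them for $\eps_1+\eps_2=0$ from Painlev\'e tau functions. Analogous theorems are known for topological recursion \cite{EMO} and for the Nekrasov--Shatashvili limit of local $\mathbb P^2$ \cite{BFGW}. With both parameters present, the equations have been related to blowup equations \cite{Sun} and compared with quantum Painlev\'e equations \cite{BST}. We know of no proof of the two-parameter statement in the literature, and of no result to all orders for the exceptional groups.

\subsection{Plan of the proof}
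Braverman \cite{Br} showed that the partition function with a Borel structure along a line solves the non-stationary Toda equation. In Section \ref{S:whit} we recover $Z^{\inst}$ from this solution exactly.

In Section \ref{S:space} we extend the quantized phase space, together with the evolution in $Q$, over the complete fibres $A_u$. Perturbation theory on the open phase space has small denominators. On the complete fibres the obstructions lie in finite-dimensional cohomology groups, and in Section \ref{S:periods} we show that these groups form the de Rham complex of $\B^\circ$. The Poincar\'e lemma then gives a conserved quantity for each class in $H^1(A_u,\CC)$.

In Section \ref{S:weak} we compute these quantities near $Q=0$ and find that they act on $Z$ as $a_i$ and $\eps_1\eps_2\p_i$. Section \ref{S:proof} deduces Theorem \ref{T:main} by changing the polarization, as in \cite{Wi,ABK}.

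\section{From the Whittaker function to the partition function}\label{S:whit}

\subsection{The non-stationary Toda equation}
From now on $\hbar=\eps_1$, $\kap=\eps_2$ and $\eta=\hbar\kap$. Both $\hbar$ and $\kap$ have degree $1$. Let $\fD$ be the $\CC[\hbar]$-algebra generated by the $e^\lam$ and $p=\hbar\p_x$. We regard \eqref{E:H} as an element of $\fD[Q]$.

Let $\cU^{d,\beta}_{G,B}$ be the Uhlenbeck space of framed bundles with a reduction of degree $\beta\in\Lambda$ to a Borel subgroup along the horizontal line \cite{BFG}. Let $J_{d,\beta}(a,\hbar,\kap)$ be the equivariant integral of $1$ over it. Signs are chosen so that $J_{0,\lam_i}^{-1}=\hbar(\alpha_i(a)+\hbar)$ for $i\geq1$ and $J_{1,\lam_0}^{-1}=\hbar(\kap-\theta(a)+\hbar)$. In this normalization \cite[Corollary 3.7]{Br} says that
\begin{equation}\label{E:br}
(\eta Q\p_Q+H)\Psi_a=\tfrac12(a,a)\Psi_a,\qquad \Psi_a=e^{(a,x)/\hbar}\sum_{d,\beta}J_{d,\beta}\,Q^de^\beta.
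\end{equation}
This equation determines the $J_{d,\beta}$ from $J_{0,0}=1$. Put $\varphi_a=\Psi_a|_{Q=0}$.

\subsection{Finite Toda algebras}\label{SS:W}
For $I\subsetneq\{0,\dots,r\}$ let $L_I$ be the reductive group with maximal torus $\TT$ and simple roots $\lam_i$, $i\in I$. Let $W_I$ be its Weyl group. The coroots of $L_I$ are among the roots $\alpha$ of $G$. Let $\WW_I$ be the two-sided Whittaker reduction of the algebra of $\hbar$-differential operators on $L_I$. Restriction to the big cell embeds it in $\fD$. We use the following facts; see \cite{BFM}, \cite[Theorem 3]{BF} and \cite[\S\S1--2]{Gi}.

\smallskip
(T1) The algebra $\WW_I$ is graded, and $\WW_I/\hbar=\cO(\fJ_I)$, where $\fJ_I$ is the universal centralizer of $L_I$. This is a smooth affine symplectic variety. If $\lam$ is dominant for $L_I$, then $e^{-\lam}\in\WW_I$, and inverting it gives $\WW_{I'}$ with $I'=\{i\in I:(\lam,\lam_i)=0\}$. Also $\WW_\emptyset=\fD$.

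\smallskip
(T2) The Casimir operators form a subalgebra $\cC_I=\CC[\h]^{W_I}[\hbar]$, which we regard as consisting of functions of $a\in\h$. The operator corresponding to $f$ is $f(p)$ plus terms of positive order in the $e^{\lam_i}$, $i\in I$. The function $\frac12(a,a)$ corresponds to $H_I=\frac12(p,p)-\sum_{i\in I}d_ie^{\lam_i}$.

\smallskip
(T3) For $|I|=r$, the graded algebra $\WW_I\supset\cC_I$ is the equivariant homology of the affine Grassmannian of the dual group of $L_I$. So it is a free right $\cC_I$-module, with one generator of degree $-k$ for each Schubert cell of dimension $k$. Localization writes its elements as $W_I$-invariant finite sums
$$
D=\sum_{\mu\in\Lambda}y^\mu D_\mu(a),\qquad f(a)y^\mu=y^\mu f(a+\hbar\mu).
$$
After extending scalars to $\CC[\h][\hbar]$ and inverting all $\alpha(a)+k\hbar$, one obtains all such sums. The fundamental class of the closure of the orbit through $\mu$ has
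$$
D_\mu=\pm\prod_{\alpha(\mu)>0}\ \prod_{k=0}^{\alpha(\mu)-1}(\alpha(a)+k\hbar)^{-1},
$$
where $\alpha$ runs over coroots of $L_I$. Integration makes $\cC_I$ a graded right $\WW_I$-module:
\begin{equation}\label{E:module}
(f\cdot D)(a)=\sum_\mu D_\mu(a)f(a+\hbar\mu).
\end{equation}

\smallskip
In the rest of this section $I=\{1,\dots,r\}$, and we drop it from $\WW_I$ and $\cC_I$. Then $H=\frac12(a,a)-Qe^{\lam_0}$ lies in $\WW[Q]$. There is a unique series
$$
\Omega=1+\sum_{d\geq1}Q^d\Omega_d,\qquad \Omega_d\in\bigoplus_\mu y^\mu\,\CC(a,\hbar,\kap),
$$
such that
\begin{equation}\label{E:Omega}
\eta Q\p_Q\Omega+H\Omega=\Omega\cdot\tfrac12(a,a).
\end{equation}
Indeed, the coefficient of $Q^dy^\mu$ is found by dividing by $\hbar\bigl(\kap d+(a,\mu)+\frac\hbar2(\mu,\mu)\bigr)$.

\begin{Thm}\label{T:walk}
In the notation of \eqref{E:module}, $Z^{\inst}=1\cdot\Omega$.
\end{Thm}

\noindent{\bf Remark.} For $SL(2)$ put $s=\alpha(a)$. Then $e^{\lam_0}=\sum_\pm(y^{\pm\lam_1}-1)\frac1{s(s\pm\hbar)}$, and $1\cdot\Omega_1=2/\hbar\kap((\hbar+\kap)^2-s^2)$. This is the equivariant volume of $\cU^1_G=\CC^2\times(\CC^2/\pm1)$.

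\smallskip
The geometric input is a version of Givental's graph space argument \cite{Giv}. For a polynomial $f$ on $\h$ put
$$
\mathcal I_{d,\beta}(f)=\sum_{w\in W}\ \sum_{\beta'+\beta''=\beta}
\frac{f(wa+\hbar\beta')\,J_{d,\beta'}(wa,\hbar,\kap)\,J_{0,\beta''}(wa,-\hbar)}{\prod_{\alpha>0}\alpha(wa)},
$$
and let $P=|W|^{-1}\prod_{\alpha>0}\alpha$.

\begin{Lem}\label{L:graph}
Each $\mathcal I_{0,\beta}(f)$ is a polynomial in $a,\hbar$, and $\mathcal I_{d,0}(P)=\int_{\cU^d_G}1$.
\end{Lem}

\begin{proof}
Let $C$ be the horizontal line, with coordinate $z$. Let $\cG\to\cG_G$ be the projection from Kashiwara's affine flag scheme to the thick Grassmannian. Its fibre is $G/B$. We recall the following from \cite{BFG}. Framed bundles are based maps $C\to\cG_G$. A quasi-map to $\cG$ is a collection of polynomial vectors $s_0(z),\dots,s_r(z)$ in the fundamental representations of the affine Lie algebra, taken up to scalars and satisfying the Pl\"ucker relations. Here $s_0$ is the underlying quasi-map to $\cG_G$. The space $\cU^{d,\beta}_{G,B}$ is the closure of the space of based maps $C\to\cG$ in the product of $\cU_G^d$ and the space of based quasi-maps.

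Define $Y=Y^{d,\beta}$ in the same way, but require only the map to $\cG_G$ to be based, and take the closure among all quasi-maps. Where $s_0(z)\ne0$, the vector $s_i(z)$ lies in a finite-dimensional space determined by $s_0(z)$, and $s_i$ is determined by finitely many values. So, locally over $\cU^d_G$, the space $Y$ is closed in a product of projective bundles. Thus $Y\to\cU^d_G$ is proper.

A torus-fixed point of $Y$ is a constant map $w\in G/B$ with defect $(d,\beta')$ at $0$ and defect $(0,\beta'')$ at $\infty$. The tautological line bundles give an $\h$-valued class $\xi$ whose restriction to this point is $wa+\hbar\beta'$. We claim that
\begin{equation}\label{E:graph}
\mathcal I_{d,\beta}(f)=\int_Yf(\xi).
\end{equation}
By symmetry it suffices to compute the equivariant multiplicity of $Y$ at a fixed point with $w=1$.

Identify the big cell of $\cG$ with the pro-unipotent group $\hat\sN=\sN_1\rtimes\sN$, where $\sN_1$ is the big cell of $\cG_G$ and $\sN$ is that of $G/B$. A quasi-map near our fixed point is a rational map $n:C\to\hat\sN$ together with a coloured divisor which bounds its poles. This divisor has degree $(d,\beta')$ inside the circle $|z|=1$ and degree $(0,\beta'')$ outside. The bound at a point is unaffected if $n$ is multiplied on the left by a map holomorphic there.

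Since $\hat\sN$ is pro-unipotent, there are unique Birkhoff factorizations
$$
n=m_+n_0=m_-n_\infty
$$
along the circle, with $m_+,n_\infty$ holomorphic inside, $m_-,n_0$ holomorphic outside, and $n_0(\infty)=n_\infty(0)=1$. They depend holomorphically on parameters. Here $n_0$ is a quasi-map of degree $(d,\beta')$ based at $\infty$, and $n_\infty$ is a quasi-map to $G/B$ of degree $\beta''$ based at $0$. The condition that $s_0$ be based means $m_-(\infty)\in\sN$. Conversely, factoring $n_\infty n_0^{-1}$ recovers $n$ from the triple $(n_0,n_\infty,m_-(\infty))$.

It remains to compare the components in $\cU^d_G$. Let $k,k_0$ be the $\sN_1$-components of $n,n_0$, and let $\nu$ be the image of $m_+$ in $\sN$. Then $k_0$ is the outer Birkhoff factor of $\nu^{-1}k\nu$, and $k$ is that of $\nu k_0\nu^{-1}$. For any $\nu$ holomorphic on the closed disc, these formulas are mutually inverse automorphisms of the space of framed bundles whose poles lie in the disc. The boundary of $\cU^d_G$ has codimension at least $2$. By Hartogs' theorem the automorphisms extend to the normalization, holomorphically in any normal space of parameters for $\nu$.

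Thus, after normalization, the germ of $Y$ is isomorphic to that of $\cU^{d,\beta'}_{G,B}\times\cU^{0,\beta''}_{G,B}\times\sN$, with $\hbar$ replaced by $-\hbar$ in the second factor. The isomorphism is equivariant for the compact torus. Equivariant multiplicities are multiplicative and unchanged by normalization, which proves \eqref{E:graph}.

For $d=0$ the space $Y$ is projective, and the first assertion follows. For $\beta=0$ the general fibre of $Y\to\cU^d_G$ is $G/B$, because a general bundle is trivial on $C$. So the direct image of $P(\xi)\cap[Y]$ is $[\cU^d_G]\cdot\int_{G/B}P(\xi)=[\cU^d_G]$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:walk}]
Put $\varphi^*_a=e^{-(a,x)/\hbar}\sum_\beta P(a-\hbar\beta)J_{0,\beta}(a,-\hbar)e^\beta$. For $D\in\WW$ let $\ell(D)$ be the coefficient of $e^0$ in
$$
\sum_{w\in W}\frac{(D\varphi_{wa})\,\varphi^*_{wa}}{\prod_{\alpha>0}\alpha(wa)}.
$$
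By Lemma \ref{L:graph}, $\ell$ takes values in $\cC$. It preserves degrees, it is right $\cC$-linear because $\varphi_{wa}$ is an eigenfunction of $\cC$, and $\ell(1)=1$. The map $D\mapsto1\cdot D$ has the same properties. The affine Grassmannian of $G$ is connected, so all generators of $\WW$ other than $1$ have negative degree. Both maps therefore kill them, and $\ell(D)=1\cdot D$.

By uniqueness $\Omega_d$ is $W$-invariant. Hence $\Omega_d=\sum D_kf_k$ with $D_k\in\WW$ and $f_k\in\CC(a,\hbar,\kap)^W$. Comparing \eqref{E:br} and \eqref{E:Omega} gives $\Psi_{wa}=\Omega\varphi_{wa}$. So $1\cdot\Omega_d=\sum\ell(D_k)f_k=\mathcal I_{d,0}(P)$, and Lemma \ref{L:graph} finishes the proof.
\end{proof}

\section{The completed phase space}\label{S:space}

\subsection{The setup}
Until Section \ref{SS:end} we fix $c\in\CC^*$ and put $\kap=c\hbar$. Equation \eqref{E:br} leads to the derivation
$$
\nabla=\kap Q\p_Q+\hbar^{-1}[H,\,\cdot\,]
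$$
of $\fD[Q^{\pm1}]$. Elements killed by $\nabla$ will be called \emph{flat}.

Put $v_0=0$. For $j\ge1$ define $v_j\in\h$ by $(v_j,\lam_i)=\delta_{ij}/n_j$ for $1\le i\le r$; then $(v_j,\lam_0)=-1$. Let $I_j=\{0,\dots,r\}\setminus\{j\}$ and introduce the coordinates
$$
x^{(j)}=x-v_j\log Q,\qquad p^{(j)}=p-\kap v_j,\qquad t_j=Q^{1/n_j}.
$$
In these coordinates $q_i=e^{\lam_i}$ for $i\in I_j$, $q_j=t_je^{\lam_j}$, and
\begin{equation}\label{E:chart}
\nabla=\kap Q\p_Q+\hbar^{-1}[H_{I_j}-d_jq_j,\,\cdot\,].
\end{equation}
Form the algebra $\WW_{I_j}[t_j^{\pm1}]$ in these coordinates. Since $-\lam_j$ is dominant for $L_{I_j}$, it contains $q_j$ and is preserved by $\nabla$. The Galois group of $t_j\mapsto Q$ acts on $x^{(j)}$ through the centre of $L_{I_j}$, so it preserves this algebra. The invariants quantize a smooth affine variety $X_j$, which is a free quotient of $\fJ_{I_j}\times\CC^*$.

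Choose $m>0$ with all $mv_j\in\Lambda$. By (T1), the function $e^{m(v_j-v_k)}$ is regular on $X_j$, and inverting it gives the algebra attached to $I_j\cap I_k$. This algebra is the same in the coordinates $j$ and $k$, because $v_j-v_k$ is orthogonal to $\lam_i$ for $i\in I_j\cap I_k$. So the $X_j$ glue to a smooth variety $X\supset T^*\TT\times\CC^*$, and the $\hbar$-adic completions of the algebras glue to a sheaf $\A$ with $\A/\hbar=\cO_X$. This sheaf carries $\nabla$ and the Euler derivation $\E$ of the grading.

The functions $e^{m(v_j-v_k)}$ are the transition functions of a line bundle $\cL$, which has sections with non-vanishing loci $X_0,\dots,X_r$. These loci are affine, so $X$ is separated and $\cL$ is ample.

On each $X_j$ we may identify $\A$ with $\cO[[\hbar]]$ so that $1$ is the unit and so that the product, the transition maps and $\nabla$ are given by algebraic differential operators at each order in $\hbar$; see \cite{Ye}. In particular, multivalued holomorphic sections of $\A$ make sense. On $T^*\TT\times\CC^*$ we represent sections by their Weyl symbols.

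\begin{Lem}\label{L:weyl}
If $f\in\cO(X_j)$, then the Weyl symbol $f(p^{(j)},q)$ defines a section of $\A/\hbar^2$ on $X_j$. The integrals $u_k$ are regular on $X$.
\end{Lem}

\begin{proof}
Both statements can be checked in codimension one, hence on $\fJ_{\{i\}}$. The ring $\cO(\fJ_{\{i\}})$ is generated by $H_{\{i\}}$, by $(v,p)$ with $(v,\lam_i)=0$, and by $e^{-\lam}$ and $(\lam,p)e^{-\lam}$ with $(\lam,\lam_i)\ge0$. Each generator is the exact Weyl symbol of an element of $\WW_{\{i\}}$; for the last one take $\hbar^{-1}[e^{-\lam},H_{\{i\}}]$. Modulo $\hbar^2$ the product of Weyl symbols is $fg+\frac\hbar2\{f,g\}$. This proves the first statement.

The variety $\fJ_{\{i\}}$ has an \'etale cover by the product of the cotangent bundle of a torus and the surface $w^2-hs^2=1$. The boundary is $s=0$, and the flow of $H$ has $\dot s$ equal to a non-zero multiple of $w$. So this flow is transversal to the boundary, and a rational first integral has no pole there.
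\end{proof}

\begin{Prop}\label{P:proper}
The map $\pi=(u_1,\dots,u_r,Q):X\to\B$ is proper with connected fibres. Its smooth fibres are abelian varieties.
\end{Prop}

\begin{proof}
The completion of the Toda fibres by divisors indexed by the affine diagram goes back to \cite{AvM}. We use the following theorem of Jin and Yun \cite{JY}. For an untwisted loop group, the Whittaker reductions attached to the Levi factors of the standard parahoric subgroups glue to a symplectic variety, and the Hitchin map of this variety is a proper integrable system over an affine space.

By homogeneity we may fix $Q$ when discussing properness. If $G$ is simply laced, the fibre of $X$ over $Q$ is the quotient of the Jin--Yun variety of $G$ by the centre of $G$.

For $G$ of type $B_r$, $C_r$, $F_4$, $G_2$ we fold, as in \cite{OT}, the affine diagram $D_{2r}^{(1)}$, $D^{(1)}_{r+2}$, $E_7^{(1)}$, $E_6^{(1)}$ respectively. This diagram has an automorphism $\varsigma$ whose orbits consist of orthogonal roots and have averages $\lam_0,\dots,\lam_r$, up to a common scale. Our open phase space is the $\varsigma$-fixed locus of the simply laced one, and $\varsigma$ extends to the completion $X'$ of the latter. The boundary divisors through a fixed point form a proper $\varsigma$-stable set of nodes. So the fixed locus is covered by the universal centralizers of the $\varsigma$-stable groups $L'$. The identity components of the maximal groups $(L')^\varsigma$ are the $L_{I_j}$. The description by the Kostant slice shows that $\fJ_{I_j}$ is a connected component of the $\varsigma$-fixed locus in the universal centralizer of the corresponding $L'$. Hence, at fixed $Q$, the variety $X$ is closed in $X'$.

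So in all cases $X$ has a proper map to an affine variety whose fibres are preserved by the flow of $H$. It follows that $X\to\operatorname{Spec}\cO(X)$ is proper with connected fibres and that every $f\in\cO(X)$ Poisson commutes with $H$.

Let $f$ be homogeneous and expand it in powers of $Q$ on $X_0$. The lowest coefficient commutes with $H_{I_0}$. It is therefore a $W$-invariant polynomial in $a$, because the flow $y\mapsto ye^{ta}$ has Zariski dense orbits for very general $a$. Subtract the corresponding element of $\CC[u,Q^{\pm1}]$ and repeat. The process stops for degree reasons, so $\cO(X)=\cO(\B)$. The last assertion is Liouville's theorem.
\end{proof}

\subsection{The unit section}\label{SS:M}
The module \eqref{E:module} for $I=I_0$ localizes to a right $\A$-module $M$. It is supported on the unit section $y=1$ of $\fJ_{I_0}\times\CC^*$. Since $\deg u_k<\deg Q$, the restriction of $u_k$ to this locus does not depend on $Q$. So the locus is a section $\sigma$ of $\pi$. Thus $M=\cO_\B[[\hbar]]$, with generator $m_0=1$, and the action is given by algebraic differential operators at each order in $\hbar$. Define
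$$
\D m=\eta Q\p_Qm-mH.
$$
Then $\D(mf)=(\D m)f+\hbar\, m\nabla f$. In particular, $\D$ commutes with flat sections.

\section{Quantum periods}\label{S:periods}

\subsection{Functions of Nilsson class}
A multivalued holomorphic function on a smooth connected variety is of \emph{Nilsson class} if its branches span a finite-dimensional space and have moderate growth. We need the following standard consequences of \cite{De}.

These functions form a ring, which is a union of algebraic vector bundles with regular flat connections. The periods of a Gauss--Manin connection belong to it. A closed $1$-form with coefficients in this ring has a primitive in it. A single-valued function of Nilsson class is regular algebraic. Near a normal crossing boundary $\prod q_i=0$, a function of Nilsson class is a finite sum of terms $q^\mu(\log q)^kf$ with $f$ holomorphic. The coefficients of its expansion along a boundary stratum are again of Nilsson class.

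Fix an affine open set $U\subset\B^\circ$. Let $R$ be the ring of functions of Nilsson class on $U$, and put $X_U=\pi^{-1}(U)$. The fundamental group of $X_U$ contains the lattice $\Pi=H_1(A_u,\ZZ)$.

\begin{Def}
Let $\gamma\in H^1(A_u,\CC)=\operatorname{Hom}(\Pi,\CC)$. A \emph{quantum period} of class $\gamma$ is a flat section $f$ of $\A$ on the universal cover of $X_U$, with coefficients of Nilsson class in each chart, such that $l^*f=f+\kap\gamma(l)$ for all $l\in\Pi$.
\end{Def}

The reduction $\bar f$ of a quantum period modulo $\hbar$ is constant on the fibres, so it belongs to $R$. Let $\Omega^1_{\mathrm{rel}}$ be the bundle of $1$-forms on $U$ modulo $dQ$. Contracting Hamiltonian vector fields with $c_1(\cL)$ gives a map
$$
\rho:\Omega^1_{\mathrm{rel}}\to R^1\pi_*\cO .
$$
It is an isomorphism because $\cL$ is ample.

\begin{Thm}\label{T:periods}
For every $\gamma$ there is a quantum period $f$ of class $\gamma$. It is unique up to adding an element of $\CC[[\hbar]]$. Up to a non-zero factor independent of $\gamma$ and $c$, the class $\rho(d\bar f)$ is the image of $\gamma$ in $H^1(A_u,\cO)$.
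\end{Thm}

Extend scalars in $\A$ from $\cO(U)$ to $R$. This is possible since all operations are differential. Let $K$ be the \v Cech complex of the two-term complex $\nabla:\A_R\to\A_R$ for the cover of $X_U$ by the charts. It is a differential graded algebra, if we write the second term as $\A_R\zeta$ with $\zeta$ odd and $\zeta^2=0$. It is complete and torsion-free over $\CC[[\hbar]]$. Denote its differential by $d_K$, and let $\delta=\hbar^{-1}d_K$ be the Bockstein differential on $H^\bullet(K/\hbar)$.

\begin{Lem}\label{L:bock}
The complex $(H^\bullet(K/\hbar),\delta)$ is isomorphic to the de Rham complex $R\otimes\Omega^\bullet(U)$.
\end{Lem}

\begin{proof}
Modulo $\hbar$, the operator $\nabla$ is a translation-invariant vector field on the fibres. So it acts by zero on $R^i\pi_*\cO=\bigwedge^iR^1\pi_*\cO$. Hence $H^\bullet(K/\hbar)=R\otimes\bigwedge^\bullet E$, where $E$ is an extension
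$$
0\to\cO_U\,\zeta\to E\to R^1\pi_*\cO\to0.
$$
The differential $\delta$ is a derivation. On $R$ it is the composition of $d$ with a linear map $\Omega^1_U\to E$. It suffices to show that this map is an isomorphism.

First, $\delta Q=cQ\zeta$. Next let $f\in\cO(U)$. By Lemma \ref{L:weyl}, the Weyl symbol $f-\kap(v_j,\p_pf)$ lifts $f$ modulo $\hbar^2$ on $X_j$. So the image of $\delta f$ in $R^1\pi_*\cO$ is, up to sign, the cocycle
$$
c\,(v_j-v_k,\p_pf)=\frac cm\,\{f,\log e^{m(v_j-v_k)}\}.
$$
Its class is $\pm\frac cm\rho(df)$. Since $c\neq0$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:periods}]
A quantum period of class $0$ satisfies $\delta\bar f=0$, so $\bar f$ is constant. Subtracting this constant, dividing by $\hbar$ and repeating proves uniqueness.

Next we show that $\hbar H^1(K)=0$. Let $z\in K^1$ be a cocycle. Its reduction is killed by $\delta$. By Lemma \ref{L:bock} it therefore equals $\delta f$ for some $f\in R$. Choosing a suitable lift $f_0\in K^0$ of $f$, we get $\hbar z=d_Kf_0+\hbar^2z_1$ with $z_1$ a cocycle. Repeating with $z_1$ gives $\hbar z=d_K(f_0+\hbar f_1+\cdots)$.

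The Gauss--Manin connection is trivial over $R$, and $\pi$ has a section. By the algebraic de Rham theorem, $\gamma$ is thus represented by a \v Cech--de Rham cocycle $(\omega_j,f_{jk})$ on $X_U$ with coefficients in $\cO_X\otimes R$. On the universal cover choose primitives $\phi_j$ of $\omega_j$ with $\phi_k-\phi_j=f_{jk}$. Then $l^*\phi_j=\phi_j+\gamma(l)$.

Regard $\phi=(\phi_j)$ as a multivalued $0$-cochain of $\A$, using the trivializations on the charts. A differential operator which kills constants sends $\phi_j$ into $\cO_X\otimes R$. So $d_K\phi$ is a cocycle in $K^1$. By the previous step, $\kap\,d_K\phi=d_Kh$ for some $h\in K^0$. Then $f=\kap\phi-h$ is the required period. Finally, $\delta\bar f$ is the class of $-c\,d_K\phi$, whose image in $R^1\pi_*\cO$ is $-c[f_{jk}]$. Together with the formula in the proof of Lemma \ref{L:bock}, this gives the last assertion.
\end{proof}

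By uniqueness, the quantum periods for different $U$ are analytic continuations of one another. Moreover, if $f$ is a quantum period, then $\E f$ is a quantum period of the same class. So
\begin{equation}\label{E:euler}
(\E-1)f\in\CC[[\hbar]].
\end{equation}

\subsection{The free energy of a frame}\label{SS:frame}
A \emph{frame} $e$ is a collection of quantum periods $\hat a_1,\dots,\hat a_r,\hat b_1,\dots,\hat b_r$ with
$$
[\hat a_i,\hat a_j]=[\hat b_i,\hat b_j]=0,\qquad[\hat a_i,\hat b_j]=\eta\,\delta_{ij}.
$$
Consider a frame near a point of $\sigma$ where the reductions $a_i$ of the $\hat a_i$, together with $Q$, are coordinates on $\B$. We then call the frame \emph{admissible} at this point.

The map $f\mapsto m_0f(\hat a,Q)$ identifies $\cO[[\hbar]]$ with $M$, in the analytic topology. Under this identification $\hat a_i$, $\hat b_i$ and $\D$ act as $a_i$, $\eta\p_i+f_i$ and $\eta Q\p_Q+f_0$, for some functions $f_i$. The last $r+1$ operators commute, so
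$$
\sum_{i=1}^r f_i\,da_i+f_0\frac{dQ}Q=dF^e
$$
for some $F^e\in\cO[[\hbar]]$, unique up to a constant. In other words, $M$ is identified with $\cO[[\hbar]]\,e^{F^e/\eta}$, on which $\hat a_i$, $\hat b_i$, $\D$ act as $a_i$, $\eta\p_i$, $\eta Q\p_Q$, and $m_0$ corresponds to $e^{F^e/\eta}$.

\section{Quantum periods at weak coupling}\label{S:weak}

The goal of this section is to prove the following.

\begin{Thm}\label{T:weak}
There is a frame $e=(\hat a,\hat b)$, homogeneous of degree $1$, whose classes form a basis of $H^1(A_u,\CC)$ and for which the expansion of $dF^e$ at $Q=0$ is $dF$. The reduction of $\hat a$ is the coordinate $a$ of Section \ref{SS:toda}.
\end{Thm}

We take $U=\{\Delta(u,Q)\neq0\}\subset\B^\circ$, where $\Delta$ is a polynomial not divisible by $Q$.

\subsection{The expansion at $q=0$}\label{SS:corner}
For general $p$, the function $\Delta$ does not vanish at $q_0=\dots=q_r=0$. So every $\hbar$-coefficient of a quantum period has an expansion there in powers and logarithms of the $q_i$.

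The operator $\kap Q\p_Q+\hbar^{-1}[\frac12(p,p),\,\cdot\,]$ multiplies the Weyl symbol $f(p)Q^de^\beta$ by $(p,\beta)+\kap d$. For $\beta\neq0$ this factor is invertible in $\CC(p)[[\hbar]]$. So we may apply Birkhoff's procedure, order by order in $q$. It gives an automorphism $\Theta$, a product of exponentials of $\hbar^{-1}[w,\,\cdot\,]$ with $w\in\CC(p)[q][[\hbar]]$ of increasing positive order in $q$, such that
$$
\Theta\nabla\Theta^{-1}=\kap Q\p_Q+\hbar^{-1}[H',\,\cdot\,],\qquad H'=\tfrac12(p,p)+O(Q),
$$
where $H'$ depends only on $p$, $Q$ and $\hbar$.

Let $f$ be a quantum period. Decompose $\Theta f$ into terms of the form $e^{(\mu,x)}$ times a polynomial in $x$, with $\mu\in\h$. On the terms with a given $\mu\ne0$, the reduction of $\Theta\nabla\Theta^{-1}$ modulo $\hbar$ is multiplication by $(\mu,p)+O(Q)$ plus a locally nilpotent operator. Hence these terms vanish.

The loops $x\mapsto x+2\pi i\nu$, with $p$ and $Q$ fixed, are homotopic to loops in a fibre. So they change $f$ by constants, and $\Theta f-\kap(v,x)$ is independent of $x$ for some $v\in\h$. Flatness now gives
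\begin{equation}\label{E:lead}
\Theta f=\kap(v,x)-(v,p)\log Q+f_*(p)+O(Q).
\end{equation}
The remainder is a power series in $Q$ determined by $v$. Thus $f$ is determined by the pair $(v,f_*)$, and its expansion contains only non-negative integral powers of the $q_i$.

Near $q=0$ a fibre is a graph $p=p_0+O(q)$, and the integral of $(p,dx)$ over the loop $\nu$ is $2\pi i(\nu,p_0)+O(q)$. The derivatives of these integrals with respect to $p_0$ are periods of holomorphic $1$-forms on the fibre. So the loops are independent in $\Pi$, and every $v$ occurs in \eqref{E:lead}.

Continuation around $q_0=0$ replaces $f_*$ by $f_*-2\pi i(v,p)$. It follows that there are $\h$-valued quantum periods $\hat a$ and $\hat b$ with
\begin{equation}\label{E:ab}
\Theta\hat a=p,\qquad\Theta\hat b=\kap x-p\log Q+\psi(p)+O(Q).
\end{equation}
The classes of their components are independent by Theorem \ref{T:periods}, so they form a basis of $H^1(A_u,\CC)$. Modulo $\hbar$ the map $\Theta$ is a product of Hamiltonian flows, which preserve the integrals of $(p,dx)$. So the reduction of $\hat a$ is the coordinate $a$ of Section \ref{SS:toda}.

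It remains to find $\psi$. For this we use the symmetry of each chart.

\subsection{The expansion at $q_j=0$}
On $\fJ_{I_j}\times\{t_j=0\}$ the $u_k$ commute with $H_{I_j}$, so they are functions of the variable $a$ of (T2). Over a dense open set of values of $a$, the coefficients of a quantum period along $t_j=0$ are therefore of Nilsson class. By (T3) we may write them in the coordinates $(a,y)$, on a Galois cover of that part of $\fJ_{I_j}$ with group $W_{I_j}$.

The functions $\alpha(p^{(j)})$, for $\alpha$ a positive coroot of $L_{I_j}$, are exactly the positive real affine roots $\alpha(p)+n\kap$ supported on $I_j$. The group $W_{I_j}$ acts linearly on $p^{(j)}$. So it acts on $p$ as a parabolic subgroup of the affine Weyl group $W\ltimes\kap\Lambda$. Put
$$
\chi_j(p)=-\sum_\alpha\sG_1\bigl(\alpha(p^{(j)})+\hbar\bigr),
$$
with the sum over the positive coroots of $L_{I_j}$. Let $\Theta_j$ be the restriction of $\Theta$ to $q_j=0$.

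\begin{Lem}\label{L:cfun}
We have $\Theta_j(a)=p^{(j)}$ and $\Theta_j(\log y)=x^{(j)}+\hbar\,\p_p\chi_j+\const$.
\end{Lem}

\begin{proof}
We work in the coordinates of chart $j$. By \eqref{E:chart}, $\Theta_j(H_{I_j})=\frac12(p^{(j)},p^{(j)})$. Only functions of $p$ commute with this element. By (T2), $\Theta_j$ therefore sends each $f\in\cC_{I_j}$ to $f(p^{(j)})$. We use the branch with $\Theta_j(a)=p^{(j)}$. The commutation relations then show that $\Theta_j(y^\mu)$ is $e^\mu$ times a function of $p$.

Let $\lam$ be dominant for $L_{I_j}$, and write $e^{-\lam}=\sum y^\mu D_\mu$. Since $\Theta_j(e^{-\lam})$ is $e^{-\lam}$ plus higher terms, we have $D_{-\lam}\ne0$, and only $\mu\ge-\lam$ occur. By $W_{I_j}$-invariance, $e^{-\lam}$ is supported on the closure of the orbit through $-\lam$. Its degree is minus the dimension of this orbit. So it is a constant multiple of the fundamental class. The formula in (T3) gives
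$$
\Theta_j(y^{-\lam})=\const\cdot e^{-\lam}\prod_\alpha\prod_{k=0}^{\alpha(\lam)-1}\bigl(\alpha(p^{(j)})-k\hbar\bigr)=\const\cdot e^{\chi_j}e^{-\lam}e^{-\chi_j}.
$$
Dominant weights span $\Lambda$, so the lemma follows on taking logarithms.
\end{proof}

Put
$$
\Phi(p)=\sum_{\alpha>0}\bigl(\sG_2(\alpha(p)+\hbar)+\sG_2(\kap-\alpha(p)+\hbar)\bigr),
$$
where the sum is over the positive roots of $G$.

\begin{Lem}\label{L:pert}
We have $\psi=\eta\,\p_p\Phi+Cp+\const$, where $C$ is a matrix with entries in $\CC$.
\end{Lem}

\begin{proof}
Note that $\kap x-p\log Q=\kap x^{(j)}-p^{(j)}\log Q$. By \eqref{E:ab} and Lemma \ref{L:cfun}, the terms of order zero in $t_j$ of $\hat a$ and $\hat b$ are, up to constants,
\begin{equation}\label{E:boundary}
a\qquad\text{and}\qquad\kap\log y-a\log Q+(\psi-\eta\,\p_p\chi_j)(a+\kap v_j).
\end{equation}
The span of their components and of the constants is stable under analytic continuation on the above open part of $\fJ_{I_j}$. Hence the second derivative of $\psi$ is single-valued, and $\psi-\eta\,\p_p\chi_j$ is $W_{I_j}$-equivariant modulo affine-linear maps.

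The identity $\sG_2(s)+\sG_1(s)=\sG_2(s+\kap)$ shows that
$$
\Phi-\chi_j=\sum_\alpha\sG_2(\alpha(p)+m_\alpha\kap+\hbar).
$$
Here $\alpha$ runs over all roots of $G$, and $\alpha+m_\alpha\kap$ is the lowest positive affine root with linear part $\alpha$ that is not supported on $I_j$. The group $W_{I_j}$ permutes these affine roots. So $\Phi-\chi_j$ is $W_{I_j}$-invariant.

Let $\psi'=\psi-\eta\,\p_p\Phi$. Its second derivative is a tensor invariant under every $W_{I_j}$, and hence under the translations $\kap\Lambda$. By induction on the order in $\hbar$, this tensor is constant.

Finally, \eqref{E:euler} and \eqref{E:ab} give $(\E-1)\psi=2h^\vee p+\const$. The same equation holds for $\eta\,\p_p\Phi$, because $\sum_{\alpha>0}\alpha(p)^2=h^\vee(p,p)$. Thus $\psi'$ is a polynomial in $p$ over $\CC[[\hbar]]$ which is homogeneous of degree $1$ up to a constant.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:weak}]
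The series $\eta\,\sG_2(\hbar+\kap-s)$ and $\eta\,\sG_2(s)$ differ by a quadratic form in $s,\hbar$. So Lemma \ref{L:pert} and \eqref{E:boundary} allow us to add linear combinations of the $\hat a_i$ and constants to $\hat b$ in such a way that, on $X_0$, the terms of order zero in $Q$ of $\hat a$ and $\hat b$ become
$$
a\qquad\text{and}\qquad \hat b^0=\kap\log y+\eta\,\p_a\log Z^{\pert}.
$$
We take $\log y=0$ on $\sigma$. These terms are homogeneous of degree $1$. By \eqref{E:euler}, so are $\hat a$ and $\hat b$.

Every coefficient of $\hat a$ and of $\hat b-\kap\log y$ is single-valued in $y$ and of Nilsson class. So it is a Laurent polynomial in $y$. After inverting $\hbar$ at each order in $Q$, we may therefore conjugate by $\Omega$. By \eqref{E:Omega}, the elements $\Omega^{-1}\hat a\Omega$ and $\Omega^{-1}\hat b\Omega$ are killed by $\kap Q\p_Q+\hbar^{-1}[\frac12(a,a),\,\cdot\,]$. On the terms containing $Q^dy^\mu$ with $d>0$, this operator is multiplication by a non-zero function plus a locally nilpotent operator. So these terms vanish, and
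$$
\hat a=\Omega\,a\,\Omega^{-1},\qquad\hat b=\Omega\,\hat b^0\,\Omega^{-1}.
$$
Since $[a_i,\log y_j]=\hbar\delta_{ij}$, this is a frame.

Consider the map $m\mapsto(m\Omega)Z^{\pert}$ on the $Q$-expansions of sections of $M$. By \eqref{E:module}, $\log y$ acts on $M$ as $\hbar\p_a$. Together with \eqref{E:Omega}, this shows that our map transforms $\hat a_i$, $\hat b_i$, $\D$ into $a_i$, $\eta\p_i$, $\eta Q\p_Q$. By Theorem \ref{T:walk} it sends $m_0$ to $Z$. Hence $dF^e=d(\eta\log Z)$.
\end{proof}

\section{Proof of the holomorphic anomaly equations}\label{S:proof}

Let $V$ be the complex span of the frame of Theorem \ref{T:weak}. We identify $V$ with $H^1(A_u,\CC)$. Reduction modulo $\hbar$ also identifies it with the span of the functions $a_i$ and $b_i=\p_iF_{0,0}$. By Theorem \ref{T:periods}, the resulting identification of these functions with cohomology classes does not depend on $c$.

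\subsection{The period matrix}\label{SS:period}
By Theorem \ref{T:periods}, $H^{1,0}(A_u)$ consists of the elements of $V$ whose reduction has zero differential in $\Omega^1_{\mathrm{rel}}$ at $u$. So it is spanned by the components of $b-\tau(u)a$, where
$$
\tau=-\log Q+2\sum_{\alpha>0}\log\alpha(a)\;\alpha\otimes\alpha+O(Q).
$$

Let $\omega$ be an alternating form on $V$ which vanishes on all these subspaces. The coefficient of $(\log Q)^2$ gives $\omega(a_i,a_j)=0$. The coefficient of $\log Q$ shows that the matrix $\omega(a_i,b_j)$ is symmetric. The coefficient of $\log\alpha(a)$ shows that it commutes with $\alpha\otimes\alpha$. As the root system is irreducible, this matrix is scalar, and then $\omega(b_i,b_j)=0$. Thus the commutator on $V$ is proportional to the polarization.

Call an element of $V$ real if its class takes values in $2\pi i\RR$. By \eqref{E:ab}, each $\hat b_i$ becomes real after adding a combination of the $\hat a_j$. Continuation around $q_0=0$ then shows that the $2\pi i\,\hat a_j$ are real. After a further real change we may assume that the new $\hat b_i$ commute. The total change is $\hat b\mapsto\hat b+C\hat a$ with $C$ symmetric, so it adds a quadratic form to $F_{0,0}$.

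In this normalization $-\tau/2\pi i$ is the period matrix of $A_u$ in a real symplectic basis, and $H^{0,1}$ is spanned by the components of $b+\bar\tau a$. That is,
\begin{equation}\label{E:conj}
H^{0,1}(A_u)=N_S\qquad\text{for}\quad S=-(\tau+\bar\tau)^{-1}.
\end{equation}
By Riemann's relations $\tau+\bar\tau$ is definite, and it is positive for small $Q$. These relations also show that the real Lagrangian subspace spanned by the $\hat a_i$ is everywhere transversal to $H^{1,0}$. So our frame is admissible on the whole universal cover of $\B^\circ$, and the coefficients of $F^e$ are holomorphic there. Their expansions at a general point of $Q=0$ converge, since those of functions of Nilsson class do. We now write $F$ for $F^e$.

\subsection{Change of polarization}\label{SS:change}
Let $e'=(\hat a',\hat b')$ be an admissible frame in $V$, and let $N$ be the span of the $\hat a'_i$. A change of frame which preserves $N$ amounts to a linear change of the coordinates $a'$ and the addition of a quadratic form to $F^{e'}$. So the terms of positive order in $\hbar$ of $dF^{e'}$, regarded as $1$-forms on $\B$, depend only on $N$.

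To compute them near a point $u$, replace $\hat b$ by $\hat b'=\hat b-\tau(u)\hat a$. Then $N=N_S$ is spanned by the components of $\hat a'=\hat a-S\hat b'$. The operator $T_S=\exp(\frac\eta2\sum S^{ij}\p_i\p_j)$ acts on the module of Section \ref{SS:frame} by formal stationary phase. The critical point is non-degenerate near $u$, because the Hessian of the new leading term vanishes at $u$. The operator $T_S$ commutes with $\p_i$ and $Q\p_Q$, and $T_S\circ(a-\eta S\p)=a\circ T_S$. Hence
\begin{equation}\label{E:fourier}
e^{F^{e'}/\eta}=T_S\,e^{(F-\frac12(a,\tau(u)a))/\eta}.
\end{equation}

In particular, $F^{e'}$ contains only even powers of $\hbar$. Let $F^N_k$ be its coefficient of $\hbar^{2k}$, with the constant fixed by \eqref{E:fourier}. For $k\ge2$ it is homogeneous of degree $2-2k$, so
\begin{equation}\label{E:hom}
F^N_k=(2-2k)^{-1}\,dF_k^N(\E).
\end{equation}
At the point $u$ the stationary phase expansion is \eqref{E:feynman}. Thus
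\begin{equation}\label{E:value}
F_k^N(u)=\sum_{n+g=k}(1+c)^{2n}c^gF^S_{n,g}(u),\qquad k\ge2.
\end{equation}
For $k=1$, stationary phase adds $-\frac12\log\det\bigl(1-S(\tau-\tau(u))\bigr)$ to $F_{0,1}$ and leaves $F_{1,0}$ unchanged.

\begin{Lem}\label{L:mono}
Analytic continuation along loops in $\sigma(\B^\circ)$ preserves $V$.
\end{Lem}

\begin{proof}
Continuation preserves homogeneity and commutators. By Theorem \ref{T:periods}, it therefore takes $(\hat a,\hat b)$ to $(\hat a'+\hbar s,\hat b'+\hbar t)$, where $e'=(\hat a',\hat b')$ is a frame in $V$ and $s,t\in\CC^r$. The free energy of this frame is $F^{e'}(a'-\hbar s,Q)+\hbar(t,a')$. Its coefficient of $\hbar$ is $(t,a')-(s,b')$.

On the other hand, $M$, $m_0$ and $\D$ are single-valued. So this free energy is, up to a constant, the continuation of $F$, which has no term linear in $\hbar$. The functions $a_i,b_i$ are linearly independent modulo constants, and hence $s=t=0$.
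\end{proof}

\subsection{End of the proof}\label{SS:end}
By Lemma \ref{L:mono}, the value of $dF^N_k$ at $u$ depends only on the point $u\in\B^\circ$ and the subspace $N\subset H^1(A_u,\CC)$. It does not depend on the path used to reach $u$. By \eqref{E:hom}, the same holds for $F^N_k(u)$ when $k\ge2$. Thus $u\mapsto F^{N(u)}_k(u)$ is single-valued for any field $N(u)$ of Lagrangian complements to $H^{1,0}$.

Suppose that $N(u)$ is algebraic. Zariski locally, choose an algebraic family of frames $e'(u)$ adapted to it. Their coordinates in $V$ are of Nilsson class. By the construction of Section \ref{SS:frame}, the value at $u$ of each coefficient of $dF^{e'(u)}$ is a polynomial, with algebraic coefficients, in the following quantities: these coordinates, finitely many derivatives at $\sigma(u)$ of coefficients of quantum periods, and the inverse of $\det(\p a'/\p u)$ at $u$. By the last assertion of Theorem \ref{T:periods}, this determinant is a nowhere vanishing algebraic function of $u$. So $F_k^{N(u)}(u)$ is of Nilsson class. Being single-valued, it is regular.

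All of this holds for every $c\ne0$. For fixed $k$ the polynomials $(1+c)^{2n}c^{k-n}$, $0\le n\le k$, are linearly independent. Using $k+1$ values of $c$, we separate the individual terms in \eqref{E:value}, in the coefficients of $F$, and in $dF_1^N$. This proves parts (1) and (2) of Theorem \ref{T:main}. By \eqref{E:conj}, it also proves the single-valuedness in part (3).

It remains to derive \eqref{E:hae}. Since $T_{S+S'}=T_{S'}T_S$, the derivative of \eqref{E:feynman} with respect to $S$ is given by the heat equation in the frame $e'$. This yields the bracket in \eqref{E:hae}, with $D_i$ replaced by $\p/\p a'_i$ and with $N$ held fixed. The subspace $H^{0,1}(A_u)$ depends antiholomorphically on $u$. So the holomorphic derivatives of $\hat F_{n,g}$ are computed with $N$ fixed, while $\bar\p$ acts only through $S$. Finally, at $u$ we have
$$
da'=da,\qquad\p_i\p_ja'_k=\sum_l\bigl((\tau+\bar\tau)^{-1}\bigr)^{kl}\,\p_i\tau_{jl}.
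$$
These are the Christoffel symbols of $\tau+\bar\tau$. So first and second derivatives in $a'$ at $u$ are covariant derivatives, and Theorem \ref{T:main} is proved.

For Corollary \ref{C:main}, recall that Lagrangian complements to $H^{1,0}$ form an algebraic torsor under $\operatorname{Sym}^2(\Omega^1_{\mathrm{rel}})^*$. So $S+S'$ is an algebraic propagator whenever $S'$ has constant components in the coordinates $u_k$. By Theorem \ref{T:main}(2), $F_{n,g}^{S+S'}$ is a polynomial in these components with coefficients in $\cO(U)$. Substituting $S'=-S$ in this polynomial gives the corollary. \qed

\begin{thebibliography}{BGMT}

\bibitem[ABK]{ABK} M.~Aganagic, V.~Bouchard and A.~Klemm, \emph{Topological strings and (almost) modular forms}, Comm. Math. Phys. \textbf{277} (2008).

\bibitem[AvM]{AvM} M.~Adler and P.~van Moerbeke, \emph{The Toda lattice, Dynkin diagrams, singularities and Abelian varieties}, Invent. Math. \textbf{103} (1991).

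\bibitem[BCOV]{BCOV} M.~Bershadsky, S.~Cecotti, H.~Ooguri and C.~Vafa, \emph{Kodaira--Spencer theory of gravity and exact results for quantum string amplitudes}, Comm. Math. Phys. \textbf{165} (1994).

\bibitem[BE]{BE} A.~Braverman and P.~Etingof, \emph{Instanton counting via affine Lie algebras II: from Whittaker vectors to the Seiberg--Witten prepotential}, in: Studies in Lie Theory, Progr. Math. \textbf{243} (2006).

\bibitem[BF]{BF} R.~Bezrukavnikov and M.~Finkelberg, \emph{Equivariant Satake category and Kostant--Whittaker reduction}, arXiv:0707.3799.

\bibitem[BFG]{BFG} A.~Braverman, M.~Finkelberg and D.~Gaitsgory, \emph{Uhlenbeck spaces via affine Lie algebras}, arXiv:math/0301176.

\bibitem[BFGW]{BFGW} P.~Bousseau, H.~Fan, S.~Guo and L.~Wu, \emph{Holomorphic anomaly equation for $(\mathbb P^2,E)$ and the Nekrasov--Shatashvili limit of local $\mathbb P^2$}, arXiv:2001.05347.

\bibitem[BFM]{BFM} R.~Bezrukavnikov, M.~Finkelberg and I.~Mirkovi\'c, \emph{Equivariant ($K$-)homology of affine Grassmannian and Toda lattice}, arXiv:math/0306413.

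\bibitem[BGMT]{BGMT} G.~Bonelli, P.~Gavrylenko, I.~Majtara and A.~Tanzini, \emph{Surface observables in gauge theories, modular Painlev\'e tau functions and non-perturbative topological strings}, arXiv:2410.17868.

\bibitem[Br]{Br} A.~Braverman, \emph{Instanton counting via affine Lie algebras I: equivariant $J$-functions of (affine) flag manifolds and Whittaker vectors}, arXiv:math/0401409.

\bibitem[BST]{BST} G.~Bonelli, A.~Shchechkin and A.~Tanzini, \emph{Refined Painlev\'e/gauge theory correspondence and quantum tau functions}, arXiv:2502.01499.

\bibitem[De]{De} P.~Deligne, \emph{\'Equations diff\'erentielles \`a points singuliers r\'eguliers}, Lecture Notes in Math. \textbf{163}, Springer, 1970.

\bibitem[EMO]{EMO} B.~Eynard, M.~Mari\~no and N.~Orantin, \emph{Holomorphic anomaly and matrix models}, JHEP 06 (2007), 058.

\bibitem[Gi]{Gi} V.~Ginzburg, \emph{Nil Hecke algebras and Whittaker $\mathcal D$-modules}, arXiv:1706.06751.

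\bibitem[Giv]{Giv} A.~Givental, \emph{Equivariant Gromov--Witten invariants}, Internat. Math. Res. Notices (1996), no.~13.

\bibitem[HK1]{HK1} M.-x.~Huang and A.~Klemm, \emph{Holomorphic anomaly in gauge theories and matrix models}, arXiv:hep-th/0605195.

\bibitem[HK2]{HK2} M.-x.~Huang and A.~Klemm, \emph{Direct integration for general $\Omega$ backgrounds}, arXiv:1009.1126.

\bibitem[Hu]{Hu} M.-x.~Huang, \emph{On gauge theory and topological string in Nekrasov--Shatashvili limit}, arXiv:1205.3652.

\bibitem[JY]{JY} X.~Jin and Z.~Yun, \emph{Mirror symmetry of the affine Toda systems}, arXiv:2605.21159.

\bibitem[KW]{KW} D.~Krefl and J.~Walcher, \emph{Extended holomorphic anomaly in gauge theory}, arXiv:1007.0263.

\bibitem[Nek]{Nek} N.~Nekrasov, \emph{Seiberg--Witten prepotential from instanton counting}, Adv. Theor. Math. Phys. \textbf{7} (2003).

\bibitem[NO]{NO} N.~Nekrasov and A.~Okounkov, \emph{Seiberg--Witten theory and random partitions}, in: The Unity of Mathematics, Progr. Math. \textbf{244} (2006).

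\bibitem[NY]{NY} H.~Nakajima and K.~Yoshioka, \emph{Instanton counting on blowup I}, Invent. Math. \textbf{162} (2005).

\bibitem[OT]{OT} D.~Olive and N.~Turok, \emph{The symmetries of Dynkin diagrams and the reduction of Toda field equations}, Nuclear Phys. B \textbf{215} (1983).

\bibitem[RS]{RS} A.~Reyman and M.~Semenov-Tian-Shansky, \emph{Group-theoretical methods in the theory of finite-dimensional integrable systems}, in: Dynamical Systems VII, Encyclopaedia Math. Sci. \textbf{16}, Springer, 1994.

\bibitem[Sun]{Sun} K.~Sun, \emph{Blowup equations and holomorphic anomaly equations}, arXiv:2112.14753.

\bibitem[Wi]{Wi} E.~Witten, \emph{Quantum background independence in string theory}, arXiv:hep-th/9306122.

\bibitem[Ye]{Ye} A.~Yekutieli, \emph{Twisted deformation quantization of algebraic varieties}, Adv. Math. \textbf{268} (2015).

\end{thebibliography}

\end{document}
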